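\documentclass{amsart}
\usepackage{amssymb,amsmath}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\norm[2]{\Vert{#1}\Vert_{#2}}
\newcommand\opnorm[2]{|\!|\!|{#1}|\!|\!|_{#2}}
\newcommand\wrt{\,\mathrm{d}}
\newcommand\e{\mathrm{e}}
\newcommand\vep{\varepsilon}
\newcommand\BE{\mathbb{E}} \newcommand\BP{\mathbb{P}}
\newcommand\BQ{\mathbb{Q}} \newcommand\BR{\mathbb{R}}
\newcommand\BZ{\mathbb{Z}}
\newcommand\cA{\mathcal{A}} \newcommand\cE{\mathcal{E}}
\newcommand\cG{\mathcal{G}} \newcommand\cH{\mathcal{H}}
\newcommand\cL{\mathcal{L}} \newcommand\cN{\mathcal{N}}
\newcommand\cR{\mathcal{R}} \newcommand\cS{\mathcal{S}}
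\newcommand\bH{\mathbf{H}} \newcommand\bN{\mathbf{N}}
\newcommand\bR{\mathbf{R}} \newcommand\bT{\mathbf{T}}
\newcommand\frr{\mathfrak{r}} \newcommand\fru{\mathfrak{u}}
\newcommand\GL{\mathrm{GL}}

\begin{document}

\title{Riesz transforms on covers of compact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that $M$ is an infinite Galois cover of a closed Riemannian manifold, with deck group $\Gamma$. The Riesz transform of $M$ is known to be bounded on $L^p$ for all $p$ in $(1,\infty)$ if $\Gamma$ is nonamenable or has polynomial growth. We study the remaining groups, for which $M$ has neither a spectral gap nor a doubling measure. We prove that the Riesz transform is bounded for all $p$ in $(1,\infty)$ whenever $\Gamma$ is linear over a number field, in particular whenever $\Gamma$ is polycyclic. We also prove that it is unbounded for every $p>2$ when $\Gamma$ is $\BZ\wr\BZ$ or $\BZ_2\wr\BZ^2$, and we find the range of boundedness for all wreath products over an infinite group. These results hold for every metric on the base. It follows that the Riesz transform is bounded for all $p$ in $(1,\infty)$ on universal covers of closed manifolds of dimension at most three, and that this fails in every higher dimension.
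\end{abstract}

\maketitle

\section{Introduction}

Suppose that $M$ is a complete Riemannian manifold of infinite volume, and denote by $\cL$ its nonnegative Laplace--Beltrami operator. The Riesz transform $\cR=\nabla\cL^{-1/2}$ is an isometry on $L^2$, and Strichartz \cite{Str} asked when it is bounded on $L^p$. For $p$ in $(1,2)$ it always is, by a recent theorem of R.~Chen, Jiang, B.~Li and H.-Q.~Li \cite{CJLL}. For $p>2$ the answer depends on the geometry of $M$ at infinity \cite{CD}.

There are two general settings in which the range $p>2$ is understood. The first is that of doubling manifolds with Poincar\'e inequalities, treated by Auscher, Coulhon, Duong and Hofmann \cite{ACDH}. The second is that of manifolds with Ricci curvature bounded from below and a spectral gap. Carbonaro, Mauceri and Meda \cite{CMM} showed that for these manifolds the gap is equivalent to their isoperimetric property (I), on which they built a theory of $H^1$, $BMO$ and singular integrals. In this setting $\cR$ is bounded for all $p$ in $(1,\infty)$, because the gap reduces the problem to Bakry's local estimate \cite{Ba}.

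Much less is known about manifolds of exponential growth without a spectral gap, a case singled out in \cite[Section~1.4]{ACDH}. There are results for distinguished Laplacians on certain solvable Lie groups (see \cite{HS,LM} and the references therein), and P.~Chen, Duong, J.~Li and Yan \cite{CDLY} have proved boundedness under the pointwise hypothesis $|\nabla\e^{-t\cL}f|^2\le C\,\e^{-t\cL}|\nabla f|^2$.

In this paper $M$ is a Galois cover of a closed manifold, with infinite deck group~$\Gamma$. Then $M$ has property (I) exactly when $\Gamma$ is nonamenable (\cite{Br} and \cite[Section~9]{CMM}), and it is doubling exactly when $\Gamma$ has polynomial growth. In the latter case too $\cR$ is bounded for all $p$ in $(1,\infty)$, by a theorem of Dungey \cite{D}. This suggests that a cocompact group of isometries might be enough by itself. We show that it is not, and that the answer depends on the algebraic structure of $\Gamma$.

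Our first result is positive: \emph{if $\Gamma$ is linear over a number field, then $\cR$ is bounded on $L^p$ for all $p$ in $(1,\infty)$} (Theorem~\ref{t: linear}). This covers all polycyclic groups and the solvable Baumslag--Solitar groups. No assumption is made on the metric of the base.

Our second result is negative: \emph{if $\Gamma$ is amenable and maps onto $\BZ\wr\BZ$ or onto $\BZ_2\wr\BZ^2$, then $\cR$ is unbounded on $L^p$ for every $p>2$}, again for every metric (Theorem~\ref{t: negative}). Since $\BZ\wr\BZ$ embeds in $\GL_2(\BQ(t))$, the first result fails as soon as a transcendental is adjoined to the field. Together, the two methods settle the case of wreath products: \emph{if $\Gamma=L\wr H$ is amenable, with $L$ nontrivial and $H$ infinite, then $\cR$ is bounded for some, equivalently for all, $p$ in $(2,\infty)$ if and only if $L$ is finite and $H$ is virtually cyclic} (Theorem~\ref{t: wreath}).

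As far as we know, these are the first covers of closed manifolds with an unbounded Riesz transform. Earlier counterexamples, such as connected sums \cite{CD} and fractal-like manifolds \cite{CCFR,F}, are not homogeneous at large scales. Ours include hyperbolic surfaces and universal covers of closed $4$-manifolds (Corollary~\ref{c: universal}). On them $\cR$ cannot map $L^\infty$ into any space of $BMO$ type that interpolates with $L^2$ as in \cite{CMM}.

The positive result is proved in Sections~\ref{s: geom}--\ref{s: Riesz}. We identify $M$, at large scales, with a locally compact group $G$ that has real and $p$-adic parts. The heat semigroup of $M$ turns out to be asymptotic, in operator norm, to the semigroup of a random walk on $G$. This gives a gradient estimate in $L^q$ with an arbitrarily small loss in the exponent. In $L^2$ we gain a fixed power by subtracting harmonic functions of linear growth, and interpolation removes the loss. The negative result, in Section~\ref{s: obstruction}, can be read independently. Its point is that boundedness of $\cR$ forces random walks on $\Gamma$ to be diffusive in every invariant metric that embeds in $L^s$, for $s<2$ close to $2$.

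Several ideas come from earlier work. Correctors were brought to Riesz transforms on groups of polynomial growth by Alexopoulos \cite{A}, and iteration over scales in homogenisation is due to Avellaneda and Lin \cite{AL}. The group $G$ and its F{\o}lner sets are variants of constructions of Tessera \cite{Te} and of Cornulier and Tessera \cite{CT}. Proposition~\ref{p: affine} is a finite scale relative of results on cocycles in \cite{Sh,CT,ANT}. The comparison of random walks on wreath products with embeddings in $L^s$ follows Naor and Peres \cite{NP}.

We do not classify all deck groups. In particular, we leave open whether there is a cover on which $\cR$ is bounded for some, but not all, $p$ in $(2,\infty)$.

\section{Geometric assumptions} \label{s: geom}

A \emph{$\Gamma$-cover} is a connected Riemannian manifold $M$ on which the infinite discrete group $\Gamma$ acts freely, properly and cocompactly by isometries. Then $\Gamma$ is finitely generated. We write $P_t=\e^{-t\cL}$ and $Q_t=t\cL P_t$, and denote by $p_t$ the heat kernel, by $d$ the Riemannian distance and by $\opnorm{\cdot}{p}$ the operator norm on $L^p$. Constants $C$, $c$, and those implicit in $\lesssim$, may depend on $M$, on the groups and on the exponents.

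By cocompactness, $M$ is stochastically complete, and the Poincar\'e inequalities, the interior elliptic estimates and the parabolic Harnack inequality hold uniformly on balls of any fixed radius. We shall use the following facts, valid for $p$ in $(1,\infty)$.
\begin{enumerate}
\item[(S1)] The maximal functions $\sup_t|(t\cL)^kP_tf|$, $k\ge0$, and the square functions $(\int_0^\infty|(t\cL)^kP_tf|^2\wrt t/t)^{1/2}$, $k\ge1$, are bounded on $L^p$. Every symmetric Markov semigroup is bounded analytic on $L^p$ \cite{St}.
\item[(S2)] If $\varphi$ is holomorphic and bounded in each sector $|\arg z|<\theta$ with $\theta<\pi/2$, then $\sup_t\opnorm{\varphi(t\cL)}{p}<\infty$ \cite{Co}.
\item[(S3)] The operator $\nabla(I+\cL)^{-1/2}$ is bounded on $L^p$ \cite{Ba}.
\end{enumerate}

Suppose that $G$ is a second countable, compactly generated, locally compact group. We denote by $|g|$ the word length for a compact symmetric generating neighbourhood of the identity, and by $B_r$ the set $\{g:|g|\le r\}$.

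\begin{definition}
We call $G$ \emph{triangular} if there are a closed normal subgroup $U$, a finite subset $S$ and a constant $C$ with the following properties, for all $r\ge1$.
\begin{enumerate}
\item[(T1)] There is a continuous proper homomorphism, with cocompact image, from $G/U$ to a nontrivial simply connected nilpotent Lie group $N$.
\item[(T2)] Each element of $U\cap B_r$ is a product of at most $C$ elements $v$ of $B_{Cr}$, for each of which there is $a$ in $S$ such that $|a^{-n}va^n|\le C$ for all $n\ge Cr$.
\item[(T3)] There is a compact set $\Omega$ such that $U\cap B_r\subset\Omega\subset U\cap B_{Cr}$ and $m_U(\Omega^2)\le C\,m_U(\Omega)$, where $m_U$ is a right Haar measure of $U$.
\item[(T4)] There are closed normal subgroups $\{1\}=G_0\subset\dots\subset G_m=G$ such that each step is of one of three types:
\begin{enumerate}
\item[(a)] $[G,G_i]\subset G_{i-1}$;
\item[(b)] $G_i\subset G_{i-1}B_C$;
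\item[(c)] for a nonzero continuous homomorphism $\alpha_i:G\to\BR$, we have $y^{-1}gy\in G_{i-1}B_C$ whenever $g\in G_i\cap B_r$ and $\alpha_i(y)\ge Cr$.
\end{enumerate}
\end{enumerate}
A group is \emph{admissible} if a subgroup of finite index embeds as a cocompact lattice in some $G\rtimes K$, with $G$ triangular and $K$ compact, and acts freely on $(G\rtimes K)/K$.
\end{definition}

\begin{proposition} \label{p: admissible}
The following groups are admissible:
\begin{enumerate}
\item[(i)] $L\wr\BZ$, where $L$ is finite;
\item[(ii)] every infinite, finitely generated, virtually solvable subgroup $\Gamma$ of $\GL_n(\BQ)$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (i), let $U_+$ and $U_-$ be the groups of maps $\BZ\to L$ with support bounded from below and from above. The maps supported in $[0,\infty)$ and in $(-\infty,0)$ form compact open subgroups. Put $U=U_+\times U_-$ and $G=U\rtimes\BZ$. The diagonal copy of $L\wr\BZ$ is a cocompact lattice in $G$. Properties (T1)--(T4) hold with $N=\BR$, with $S$ consisting of the shift and its inverse, with $\Omega$ a compact open subgroup, and with the chain $U_+\subset U\subset G$.

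For (ii) we adapt the construction of cocompact hulls in \cite{CT}. We use standard facts on lattices in nilpotent groups \cite[Chapter~II]{R}.

\emph{Reductions.} After passing to a subgroup of finite index, $\Gamma$ is torsion free, its Zariski closure is a connected group $\bH=\bR\rtimes\bT$, with $\bR$ unipotent and $\bT$ a torus over $\BQ$, and the projection $\Lambda$ of $\Gamma$ to $\bT(\BQ)$ is torsion free. In this proof $p$ runs over the finitely many primes which occur in the denominators of $\Gamma$ and $\Lambda$, and $v$ runs over these primes and $\infty$. Thus $\Gamma$ and $\Lambda$ are discrete in $\prod_v\bH(\BQ_v)$.

Let $K_v$ be the maximal compact subgroup of $\bT(\BQ_v)$. Let $D_\infty$ be the identity component of the split part of $\bT(\BR)$, and $D_p$ the group of values at $p$ of the cocharacters of $\bT$ defined over $\BQ_p$. Then $D_v\times K_v$ has finite index in $\bT(\BQ_v)$. So we may assume that $\Lambda\subset D\times K$, where $D=\prod D_v$ and $K=\prod K_v$. The projection to $D$ maps $\Lambda$ isomorphically onto a discrete group $\Lambda'$, and $\Gamma$ is a discrete subgroup of
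$$
\cG=\Bigl(\prod\nolimits_v\bR(\BQ_v)\Bigr)\rtimes(\Lambda'\times K).
$$
The action of $\Lambda'$ on the Lie algebra of $\bR(\BQ_v)$ is diagonalisable, and its eigenvalues $\lambda$ are positive reals or powers of $p$. Hence the eigenspaces $\frr_{v,\alpha}$ may be indexed by the homomorphisms $\alpha=\log|\lambda|_v$, and $\alpha=0$ only if $\lambda=1$. The subalgebra $\fru_v$ generated by the $\frr_{v,\alpha}$ with $\alpha\ne0$ is an ideal. Put $U_v=\exp\fru_v$ and $U=\prod_vU_v$.

\emph{The lattice.} Let $A=\Gamma\cap\bR(\BQ)$, and let $\bN$ be its Zariski closure. Then $\bN\supset[\bH,\bH]$, so $U_v\subset\bN(\BQ_v)$. Since $A$ contains a lattice of $\bN(\BR)$, its closure $\bar A$ in $\prod_p\bN(\BQ_p)$ is open. As $\bar A$ is normalised by $\Gamma$, it contains the contraction group in $\bN(\BQ_p)$ of every element of $\Gamma$. These contraction groups generate an algebraic subgroup, which is normal in $\bH(\BQ_p)$ by Zariski density. The semisimple part of an element of $\Gamma$ is conjugate to its projection to $\bT$, so this subgroup contains $U_p$. Thus $\bar A\supset\prod_pU_p$.

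The group $\cG$ maps onto $\prod_p\bigl((\bR(\BQ_p)/U_p)\rtimes K_p\bigr)$, in which every compact set lies in a compact open subgroup. Choose such a subgroup containing the images of $\Gamma$ and $K$, and let $W$ be its preimage in $\prod_p\bN(\BQ_p)$. Then $W/\prod_pU_p$ is compact, and $\bar A$ has finite index in $W$. Consequently $A$ is cocompact in $\cN=\bN(\BR)\times W$. The group generated by $\Gamma$ and $K$ normalises $\cN$, and its commutators lie in $\cN$. Therefore $\cN\Gamma K$ is a closed subgroup of $\cG$, in which $\Gamma$ is a cocompact lattice. It equals $G\rtimes K$, where $G$ is the kernel of its projection to $K$. Moreover $G$ is compactly generated and $G/\cN\cong\Lambda'$. Being torsion free, $\Gamma$ acts freely on $(G\rtimes K)/K$.

\emph{The group $G$ is triangular.} The quotient $G/(U_\infty\times W)$ is a nontrivial closed subgroup of $(\bR(\BR)/U_\infty)\times(\Lambda'\otimes\BR)$. It is cocompact in its Zariski closure $N$, and (T1) follows.

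Put $\ell(g)=\log(2+\max_v\norm{g_v}{})$; then $\ell(g)\lesssim1+|g|$. Each $u$ in $U_v$ is a product of a bounded number of elements $\exp X$, with $X\in\frr_{v,\alpha}$, $\alpha\ne0$ and $\norm{X}{}\le\e^{C\ell(u)}$. This follows by induction along the lower central series of $U_v$, because $\exp(t[X_1,[\dots,X_j]])$ agrees with the group commutator of $\exp(tX_1),\exp X_2,\dots,\exp X_j$ modulo the next term. For each $(v,\alpha)$ with $\alpha\ne0$ choose $a$ in $G$ with $\alpha(a)>0$. After multiplication by an element of $U_v$ we may assume that $a_v\in\exp(\frr_{v,0})D_v$. Then $\mathrm{Ad}(a^{-1})$ preserves $\frr_{v,\alpha}$ and has spectral radius $\e^{-\alpha(a)}$ there. Hence $a^{-n}(\exp X)a^n$ is bounded for $n\ge C\ell(u)$. This proves (T2), and also that $|u|\lesssim\ell(u)$ on $U$.

For (T3) take $\Omega=\prod\Omega_v$. Here $\Omega_\infty$ is a word ball of radius $\e^{Cr}$ in $U_\infty$, which is a doubling group \cite{G}, and $\Omega_p$ is the subgroup of $U_p$ generated by the elements of norm at most $\e^{Cr}$. In a basis in which $\bR$ is unitriangular one sees that $\ell\lesssim r$ on~$\Omega$.

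Finally, choose complete flags, invariant under $\bR(\BQ_v)\rtimes D_v$, in the Lie algebras of $\bN(\BR)$ and of the $U_p$. They give a chain of normal subgroups ending at $\bN(\BR)\times\prod_pU_p$. Each quotient is a line on which $G$ acts by one of the characters $\lambda$, and the image in it of an element of $B_r$ has size at most $\e^{Cr}$. So the step is of type (a) if $\lambda=1$, and of type (c) otherwise. We continue the chain with $\cN$, a step of type (b), and $G$, a step of type (a).
\end{proof}

\section{Preliminary results} \label{s: prelim}

In Sections~\ref{s: prelim}--\ref{s: Riesz} we assume that $M$ is a $\Gamma$-cover and that $\Gamma$ is admissible. Scalar functions are real valued. We may suppose that $\Gamma$ itself is the lattice, that $B_1$ is $K$-invariant and, after multiplying $G$ by a circle, that $G$ is not discrete. Since $G\rtimes K$ has a lattice, $G$ is unimodular. The action of $\Gamma$ on $G=(G\rtimes K)/K$ preserves the Haar measure and the distance $|x^{-1}y|$.

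Choose relatively compact Borel fundamental domains in $M$ and in $G$, normalise the Haar measure so that they have the same measure, and choose a measure preserving Borel bijection between them. Its equivariant extension is a quasi-isometry, and \emph{we use it to identify $M$ with $G$}. Thus $1+d(x,y)$ is comparable to $1+|x^{-1}y|$. We denote the measure of a set $F$ by $|F|$, and put
$$
\rho(g)u(x)=u(xg),\qquad\partial_g=\rho(g)-I,\qquad
\omega_q(u,r)=\sup_{g\in B_r}\norm{\partial_gu}{q}.
$$
For all $\lambda,r\ge1$ we have
\begin{equation} \label{f: omega}
\omega_q(u,\lambda r)\lesssim\lambda\,\omega_q(u,r),
\qquad
\omega_q(u,r)\lesssim r\,\norm{\nabla u}{q}.
\end{equation}
The first bound is the triangle inequality. The second reduces to $r=1$, where it follows from the local Poincar\'e inequality, because $x\mapsto xg$ preserves the measure and moves points a bounded distance. If $q=2$, then $u$ may be Hilbert space valued.

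Let $V=N/[N,N]$, and let $\beta:G\to V$ be the natural homomorphism. Fix $a_1,\dots,a_d$ in $G$ whose images form a basis of $V$, and use this basis to identify $V$ with $\BR^d$. We enlarge $S$ so that it contains the $a_i$.

\begin{lemma} \label{l: geometry}
There are $C$ and $\eta$ in $(0,1]$ such that, for all $r\ge1$:
\begin{enumerate}
\item[(i)] there are Borel sets $F_r$, $F_r'$ with $F_rB_r\subset F_r'\subset B_{Cr}$ and $0<|F_r'|\le C|F_r|$;
\item[(ii)] if $n\ge r$, $g\in B_r$ and $y\in B_n$, then $y^{-1}gy=ug'$ with $u\in U\cap B_{Cn}$ and $|g'|\le Cr^\eta n^{1-\eta}$;
\item[(iii)] each $g$ in $B_r$ equals $a_{i_1}^{k_1}\cdots a_{i_j}^{k_j}\,u\,g'$, with $j\le C$, all $|k_l|\le Cr$, $u\in U\cap B_{Cr}$ and $|g'|\le Cr^{1-\eta}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\bar B_r$ be the image of $B_r$ in $G/U$, and $s:G/U\to G$ a Borel section with $s(\bar B_n)\subset B_n$ for all $n$. Take $\Omega$ as in (T3) for the radius $4r$, and put $F_r=\Omega\,s(\bar B_r)$ and $F_r'=\Omega^2s(\bar B_{2r})$. Their measures are $m_U(\Omega)|\bar B_r|$ and $m_U(\Omega^2)|\bar B_{2r}|$. Since $G/U$ is doubling, by (T1) and \cite{G}, this proves (i).

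It suffices to prove (ii) and (iii) in $N$, without the factor $u$; we then lift $g'$ to $G$ and define $u$ by the required equation. Let $1/\eta$ be the step of $N$. At large scales the length of $\exp X$ is comparable to $\max_j\norm{X_j}{}^{1/j}$, where the $X_j$ are the components of $X$ along the lower central series \cite{G}. The $j$th component of $\log(y^{-1}gy)$ is $O(rn^{j-1})$, and (ii) follows. By taking iterated commutators, every element of length at most $r$ is a product of a bounded number of real powers of the $a_i$, with exponents $O(r)$. We round the exponents to integers and move the errors to the right by (ii). This gives (iii).
\end{proof}

We shall often use the identity $\int_G\int_{zF}\varphi(y)\wrt y\wrt z=|F|\int_G\varphi$, which holds because $G$ is unimodular.

\begin{lemma} \label{l: harmonic}
There are a harmonic map $h:M\to V$, a positive definite tensor $\Sigma$ in $V\otimes V$, and a finite symmetric measure $\nu$ on $G$ with compact support, such that:
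\begin{enumerate}
\item[(i)] $h-\beta$ and $\nabla h$ are bounded;
\item[(ii)] $t^{-1}\int p_t(x,y)\,(\beta(y)-\beta(x))^{\otimes2}\wrt y\to\Sigma$ as $t\to\infty$, uniformly in $x$;
\item[(iii)] $\int\beta^{\otimes2}\wrt\nu=\Sigma$, and $\nu$ dominates a positive multiple of the Haar measure on $B_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (T2) every continuous homomorphism $G\to\BR$ is bounded on $U$, so it vanishes there. By (T1) it then factors through $\beta$. Hence $K$ acts linearly on $V$, preserving some inner product, and $\beta$ is equivariant for an affine isometric action of $\Gamma$ on $V$. A partition of unity gives a smooth equivariant map $h_0:M\to V$. Maps which are equivariant for the linear part of the action are sections of a flat Euclidean bundle over the compact manifold $\Gamma\backslash M$. The section $\cL h_0$ is a divergence, so it is orthogonal to the parallel sections, and $\cL h_0=\cL h_1$ for a smooth section $h_1$. Put $h=h_0-h_1$. The norms of $h-\beta$ and of $\nabla h$ are $\Gamma$-invariant, whence (i).

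Let $\Psi=2\sum_j(e_jh)^{\otimes2}$, where $(e_j)$ is an orthonormal frame. Then
$$
\int p_t(x,y)\,(h(y)-h(x))^{\otimes2}\wrt y=\int_0^tP_s\Psi(x)\wrt s.
$$
Now $\Psi$ too is a section of a flat Euclidean bundle over $\Gamma\backslash M$. So $P_s\Psi$ converges uniformly to its projection on the parallel sections, which is an invariant constant tensor $\Sigma\ge0$. This proves (ii). The null space of $\Sigma$ in $V^*$ is $\Gamma$-invariant, and the trace of $\Psi$ over it is a nonnegative function on $\Gamma\backslash M$ with mean zero. So $\chi\circ h$ is constant for each $\chi$ in the null space, and $\chi=0$ by (i).

The convex cone generated by the tensors $k^{\otimes2}$, $k\in\BZ^d$, is dense in the positive semidefinite cone, so it contains its interior. Since $\beta(G)\supset\BZ^d$, we obtain $\nu$ by adding finitely many point masses to a small multiple of the Haar measure on $B_2$.
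\end{proof}

Put $\cA=\int(I-\rho(g))\wrt\nu(g)$ and $\Pi_t=\e^{-t\cA}$. Then $\Pi_t=\BE\,\rho(W_t)$, where $W_t$ is the continuous time random walk on $G$ with jump measure $\nu$. By averaging the inequality $\norm{\partial_gu}{2}\le\norm{\partial_{gy}u}{2}+\norm{\partial_yu}{2}$ over $y$ in $B_1$, we get
\begin{equation} \label{f: model L2}
\omega_2(u,r)\lesssim r\,\norm{\cA^{1/2}u}{2}\qquad\forall r\ge1.
\end{equation}

\begin{lemma} \label{l: diffusive}
Suppose that $Z_s$ is either the diffusion generated by $-\cL$ and started at $x$, or the walk $xW_s$. Then, uniformly in $x$,
$$
\BP\Bigl(\sup_{s\le t}|x^{-1}Z_s|>\lambda\sqrt t\Bigr)\lesssim\e^{-c\lambda}
\qquad\forall t,\lambda\ge1.
$$
\end{lemma}

\begin{proof}
For large $r$ and a suitable $C$, the function $(1-C\,d(\cdot,F_r)/r)_+$ equals $1$ on $F_r$ and vanishes off $F_r'$. Its Rayleigh quotient is $O(r^{-2})$ for $\cL$, and also for $\cA$ by (\ref{f: omega}). So the semigroup of the process killed on leaving a ball of radius $Cr$ has norm at least $1-Ct/r^2$ on $L^2$, hence, by symmetry, on $L^\infty$. Therefore, from some starting point, the probability of travelling a distance $Cr$ by time $t$ is $O(t/r^2)$.

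The same holds from every starting point when $t\ge1$. For the walk this is clear. For the diffusion it follows from $\Gamma$-invariance and the Harnack inequality, applied between the times $t$ and $t+1$ to the probability of having left a ball. Thus, if $C_0$ is large, the probability of travelling a distance $C_0\sqrt t$ by time $t$ is at most $1/2$. The strong Markov property completes the proof.
\end{proof}

\begin{lemma} \label{l: local}
Suppose that $q\in[2,\infty)$, that $r\ge1$, and that $T$ is either $I-P_{r^2}$ or $\partial_gP_{r^2}$ with $g$ in $B_r$. Then
$$
\norm{Tu}{q}\lesssim\bigl(\lambda\,\opnorm{T}{q}+\e^{-c\lambda}\bigr)\,\omega_q(u,r)
\qquad\forall\lambda\ge1.
$$
\end{lemma}

\begin{proof}
Consider first an operator $T'$ which annihilates the constants and whose kernel is supported where $|x^{-1}y|\le R$. On $zF_R$ we have $T'u=T'\bigl(\mathbf 1_{zF_R'}(u-u(z))\bigr)$. Integration in $z$ gives
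$$
|F_R|\,\norm{T'u}{q}^q\le\opnorm{T'}{q}^q\int_{F_R'}\norm{\partial_gu}{q}^q\wrt g,
$$
so that $\norm{T'u}{q}\lesssim\opnorm{T'}{q}\,\omega_q(u,R)$.

Now write $Tu(x)=\int k(x,y)\,(u(y)-u(x))\wrt y$. Let $T_0$ be the part of this integral where $|x^{-1}y|\le\lambda r$, and $T_j$ the part where $2^{j-1}\lambda r<|x^{-1}y|\le2^j\lambda r$. By Lemma~\ref{l: diffusive} and Schur's test, $\opnorm{T_j}{q}\lesssim\exp(-c2^j\lambda)$ for $j\ge1$. Hence $\opnorm{T_0}{q}\le\opnorm{T}{q}+C\e^{-c\lambda}$. We apply the first part to each $T_j$ and sum, using (\ref{f: omega}).
\end{proof}

\section{Affine approximation and homogenisation} \label{s: homog}

Suppose that $\cH$ is a Hilbert space. For $u$ in $L^2(G;\cH)$ put $[u]=\omega_2(u,1)$, so that $\norm{\partial_gu}{2}\le|g|\,[u]$. We show that every long range of scales contains one at which $u$ is close to an affine function of $\beta$.

\begin{proposition} \label{p: affine}
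For each $\delta$ in $(0,1)$ there is $\Theta$ with the following property. Suppose that $R\ge\Theta$ and $u\in L^2(G;\cH)$. Then there are $r$, with $\max(1/\delta,R/\Theta)\le r\le\delta R$, and $\xi$ in $L^2(G;\cH^d)$ such that
\begin{equation} \label{f: affine}
\norm{\partial_gu-\xi\cdot\beta(g)}{2}+r\,\norm{\partial_g\xi}{2}\le\delta\,r\,[u]
\qquad\forall g\in B_r.
\end{equation}
Moreover $\norm{\xi}{2}\le C[u]$, with $C$ independent of $\delta$.
\end{proposition}

\begin{proof}
Consider any sequence of triples $(\Theta,R,u)$ with $\Theta\to\infty$, $R\ge\Theta$ and $[u]=1$. We omit the index, and write $A\ll B$ if $A/B\to0$. It suffices to find $r$, with $R/\Theta\ll r\ll R$, and $\xi$, with $\norm{\xi}{2}\le C$, for which the left side of (\ref{f: affine}) is $o(r)$ uniformly on $B_r$.

Put $b(g)=\partial_gu$. Then $\norm{b(g)}{2}\le|g|$ and $b(gy)=b(g)+\rho(g)b(y)$, whence
\begin{equation} \label{f: cocycle}
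b(g)+\partial_gb(y)=\rho(y)\,b(y^{-1}gy).
\end{equation}
For $a$ in $S$ put $\xi_a(k)=b(a^k)/k$. Since $\xi_a(2k)$ is the midpoint of $\xi_a(k)$ and $\rho(a^k)\xi_a(k)$,
$$
\norm{\xi_a(k)-\xi_a(2k)}{2}^2=\norm{\xi_a(k)}{2}^2-\norm{\xi_a(2k)}{2}^2.
$$
The sum of these quantities over $a$ and over all powers of two $k$ is bounded. Divide the powers of two in $[R/\Theta,R]$ into consecutive blocks of about $(\log\Theta)^{1/4}$ elements. On some block the sum is $O((\log\Theta)^{-3/4})$. Let $m\ll m'$ be the ends of this block, and put $\xi_a=\xi_a(m')$. By the Cauchy--Schwarz inequality, $\xi_a(k)=\xi_a+o(1)$ for all $a$ in $S$ and all $k$ in the block. We prove three claims, valid for \emph{every} choice of $r$ with $m\ll r\ll m'$.

\emph{First, $b(a^k)=k\,\xi_a+o(r)$ if $|k|\lesssim r$.} Indeed, $\partial_{a^k}b(a^{m'})=\partial_{a^{m'}}b(a^k)$, so that $\partial_{a^k}\xi_a=O(r/m')$. For $k\ge0$ we have $b(a^k)=m\sum_{0\le j<k/m}\rho(a^{jm})\xi_a(m)+O(m)$, and the claim follows. For $k<0$ use $b(a^k)=-\rho(a^k)b(a^{-k})$.

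\emph{Second, $b(g)=o(r)$ if $g\in U$ and $|g|\lesssim r$.} It suffices to treat one of the factors $v$ in (T2). Take a power of two $k$ comparable to $r$, and so large that (T2) applies with $n=k$. By (\ref{f: cocycle}), both $b(v)+k\,\partial_v\xi_a(k)$ and $b(v)+2k\,\partial_v\xi_a(2k)$ are $O(1)$. Subtracting the second from twice the first gives $b(v)=o(r)$.

\emph{Third, $\partial_g\xi_a=o(1)$ if $|g|\lesssim r$.} Choose a power of two $k$ with $r\ll k\ll m'$. By Lemma~\ref{l: geometry}~(ii) and the second claim at the scale $k$, we have $b(a^{-k}ga^k)=o(k)$. Now apply (\ref{f: cocycle}) with $y=a^k$, and divide by $k$.

Put $\xi=(\xi_{a_1},\dots,\xi_{a_d})$, and factor $g$ in $B_r$ as in Lemma~\ref{l: geometry}~(iii). The three claims give $b(g)=\sum_lk_l\,\xi_{a_{i_l}}+o(r)$, while $\beta(g)=\sum_lk_l\,\beta(a_{i_l})+o(r)$. Thus $b(g)=\xi\cdot\beta(g)+o(r)$.
\end{proof}

\begin{theorem} \label{t: homog}
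If $q$ is in $[2,\infty)$, then $\opnorm{P_t-\Pi_t}{q}\to0$ as $t\to\infty$.
\end{theorem}

\begin{proof}
Both semigroups are contractive on $L^\infty$, so we may take $q=2$. The function $\e^{-\lambda}$ is a uniform limit on $[0,\infty)$ of polynomials in $(1+\lambda)^{-1}$, so it is enough to compare resolvents. Let $f_1,f_2$ be unit vectors in $L^2$, and put $v=(I+t\cL)^{-1}f_1$ and $w=(I+t\cA)^{-1}f_2$. We must show that
\begin{equation} \label{f: resolvent}
\langle v,f_2\rangle-\langle f_1,w\rangle=t\,\langle v,\cA w\rangle-t\,\langle\cL v,w\rangle
\end{equation}
tends to $0$ uniformly. Note that $\norm{\cL v}{2}$ and $\norm{\cA w}{2}$ are at most $1/t$, and that $[v]+[w]\lesssim t^{-1/2}$ by (\ref{f: omega}) and (\ref{f: model L2}).

Fix a small $\delta$. For large $t$, apply Proposition~\ref{p: affine} to the pair $(v,w)$ with $R=\sqrt t$. We obtain a scale $r'$ and slopes $\xi_v,\xi_w$. Put $\lambda=\delta^{-1/2}$ and $r=r'/(C\lambda)$, with $C$ as in Lemma~\ref{l: geometry}. Then $\delta^{-1/2}\lesssim r\le\delta\sqrt t$.

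Since $0\le1-(1-\e^{-s})/s\le1-\e^{-s}$, the spectral theorem and Lemma~\ref{l: local} give
\begin{equation} \label{f: generator}
\bigl|\langle\cL v,w\rangle-r^{-2}\langle(I-P_{r^2})v,w\rangle\bigr|
\le\norm{\cL v}{2}\,\norm{(I-P_{r^2})w}{2}\lesssim\delta/t.
\end{equation}
Likewise $\langle v,\cA w\rangle=r^{-2}\langle(I-\Pi_{r^2})v,w\rangle+O(\delta/t)$, because $\BE|W_{r^2}|\lesssim r$.

Let $T$ be either $P_{r^2}$ or $\Pi_{r^2}$, and let $\mu$ be its kernel, regarded as a symmetric measure on $G\times G$. Then
\begin{equation} \label{f: form}
\langle(I-T)v,w\rangle=\tfrac12\iint(v(y)-v(x))\,(w(y)-w(x))\wrt\mu.
\end{equation}
Put $\psi(x,y)=v(y)-v(x)-\xi_v(x)\cdot(\beta(y)-\beta(x))$. For every $z$,
$$
\psi(x,y)=\psi(z,y)-\psi(z,x)+(\xi_v(z)-\xi_v(x))\cdot(\beta(y)-\beta(x)).
$$
Suppose that a positive measure $\mu'$ is supported where $|x^{-1}y|\le s$, with $s\ge1$, and that both its marginals are at most $\theta$ times the Haar measure. We square the last identity, average over the $z$ such that $x\in zF_s$, and integrate against $\mu'$. This gives
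$$
\norm{\psi}{L^2(\mu')}\lesssim\theta^{1/2}\sup_{g\in B_{Cs}}
\bigl(\norm{\partial_gv-\xi_v\cdot\beta(g)}{2}+s\,\norm{\partial_g\xi_v}{2}\bigr).
$$
For the part of $\mu$ where $|x^{-1}y|\le\lambda r$, the right side is $O(\delta r't^{-1/2})$ by (\ref{f: affine}). For the part where $2^{j-1}\lambda r<|x^{-1}y|\le2^j\lambda r$, we have $\theta\lesssim\exp(-c2^j\lambda)$, and the supremum is $O(2^j\lambda rt^{-1/2})$. Hence $\norm{\psi}{L^2(\mu)}\lesssim\delta^{1/2}rt^{-1/2}$. The same holds for $w$.

We insert these approximations in (\ref{f: form}) and use Lemma~\ref{l: harmonic}~(ii) and (iii). For both choices of $T$,
$$
r^{-2}\langle(I-T)v,w\rangle=\tfrac12\int_G\Sigma(\xi_v,\xi_w)+o(1)/t,
$$
where $o(1)$ tends to $0$ with $\delta$, uniformly in $t\ge\Theta^2$, $f_1$ and $f_2$. With (\ref{f: generator}) and its analogue for $\cA$, this shows that (\ref{f: resolvent}) tends to $0$.
\end{proof}

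\section{Estimates for the heat semigroup} \label{s: heat}

We first show that the random walk is H\"older regular of every order less than one.

\begin{lemma} \label{l: model}
Suppose that $q\in[2,\infty)$ and $\vep\in(0,1)$. Then
$$
\sup_{g\in B_r}\opnorm{\partial_g\Pi_{R^2}}{q}\lesssim(r/R)^{1-\vep}+R^{-2/q}
\qquad\forall r,R\ge1.
$$
\end{lemma}

\begin{proof}
Interpolation between (\ref{f: model L2}) and the trivial bound on $L^\infty$ gives
\begin{equation} \label{f: crude}
\opnorm{\partial_g\Pi_t}{q}\lesssim(|g|/\sqrt t)^{2/q}.
\end{equation}
Let $\varphi_i(r)$ be the supremum in the statement, restricted to $g$ in $G_i$. We prove the required bound for $\varphi_i$, for all $\vep$, by induction on $i$. It is trivial if $i=0$ or $r\ge R$. For a step of type (b) it follows at once from (\ref{f: crude}).

\emph{Type} (a). Let $z\in G_i\cap B_r$ and $\vep<1/2$. Put $\sqrt s=r^{1-\vep}R^\vep$, and fix an integer $k\ge q/\vep$. Expand $(\partial_z\Pi_s)^k$ and $\partial_z^k\Pi_{ks}$ by means of independent copies $W^1,\dots,W^k$ of $W_s$. Corresponding terms are the expectations of
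$$
\rho(z^{e_1}W^1\cdots z^{e_k}W^k)\qquad\hbox{and}\qquad\rho(z^{e_1+\dots+e_k}W^1\cdots W^k),
$$
with $e_j\in\{0,1\}$. The two group elements differ by a right factor in $G_{i-1}$, of length at most $2kr+2\sum|W^j|$. By the inductive hypothesis and Lemma~\ref{l: diffusive},
$$
\opnorm{\bigl((\partial_z\Pi_s)^k-\partial_z^k\Pi_{ks}\bigr)\Pi_{R^2}}{q}
\lesssim(\sqrt s/R)^{1-\vep}+R^{-2/q}.
$$
Also $\opnorm{(\partial_z\Pi_s)^k}{q}\lesssim r/R$ by (\ref{f: crude}), and $\opnorm{(I-\Pi_{ks})\Pi_{R^2}}{q}\lesssim s/R^2$ by analyticity. Denote by $m_j(r)$ the supremum of $\opnorm{\partial_z^j\Pi_{R^2}}{q}$ over $z$ in $G_i\cap B_r$. We have proved, for $j=k$, that
\begin{equation} \label{f: Marchaud}
m_j(r)\lesssim(r/R)^{1-2\vep}+R^{-2/q}\qquad\forall r\ge1.
\end{equation}
We lower $j$ by Marchaud's classical argument. The polynomial $(x-1)^j-2^{-j}(x^2-1)^j$ is divisible by $(x-1)^{j+1}$. Hence $m_j(r)\le2^{-j}m_j(2r)+C\,m_{j+1}(r)$, and
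$$
m_j(r)\lesssim\sum_{n\ge0}2^{-jn}\,m_{j+1}(2^nr)\qquad\forall j\ge1.
$$
So (\ref{f: Marchaud}) holds for $j=1$. As $\vep$ is arbitrary, the step is complete.

\emph{Type} (c). Let $g\in G_i\cap B_r$, and let $\tau$ be the first time at which $\alpha_i(W_t)\ge Cr$. The process $\alpha_i(W_t)$ is a nondegenerate symmetric random walk on $\BR$ with bounded jumps, so the gambler's ruin estimate gives $\BP(\tau>s)\lesssim r/\sqrt s$. Taking $\sqrt s=\lambda^{1-\vep/2}r$ and using Lemma~\ref{l: diffusive}, we get $\BP(|W_\tau|>\lambda r)\lesssim\lambda^{-1+\vep/2}$. Thus $\BE|W_\tau|^{1-\vep}\lesssim r^{1-\vep}$. By the strong Markov property at the time $\sigma=\min(\tau,R^2)$,
$$
\partial_g\Pi_{2R^2}=\BE\bigl[\partial_g\,\rho(W_\sigma)\,\Pi_{2R^2-\sigma}\bigr]
=\BE\bigl[\rho(W_\sigma)\,\partial_{W_\sigma^{-1}gW_\sigma}\,\Pi_{2R^2-\sigma}\bigr].
$$
The event $\tau>R^2$ contributes $O(r/R)$. On its complement $W_\sigma^{-1}gW_\sigma$ lies in $G_{i-1}B_C$. Therefore
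$$
\opnorm{\partial_g\Pi_{2R^2}}{q}
\lesssim r/R+\BE\,\varphi_{i-1}(2|W_\tau|+r+C)+R^{-2/q}
\lesssim(r/R)^{1-\vep}+R^{-2/q}.
$$
Replacing $R$ by $R/\sqrt2$ ends the proof.
\end{proof}

\begin{proposition} \label{p: Holder}
Suppose that $q\in[2,\infty)$ and $\vep\in(0,1)$. Then
$$
\omega_q(P_{R^2}f,r)\lesssim(r/R)^{1-\vep}\,\norm{f}{q}\qquad\forall r,R\ge1.
$$
\end{proposition}

\begin{proof}
Let $\vep<1/3$ and $J\ge2$. By Lemma~\ref{l: model} and Theorem~\ref{t: homog}, there is $r_0=r_0(J)$ such that $\opnorm{\partial_gP_{J^2r^2}}{q}\le C_\vep J^{-1+\vep}$ for $r\ge r_0$ and $g\in B_r$. By Lemma~\ref{l: local}, at the scale $Jr$ and with $\lambda=J^\vep$,
$$
\omega_q(P_{J^2r^2}u,r)\le C_\vep'\,J^{-1+2\vep}\,\omega_q(u,Jr)\qquad\forall r\ge r_0.
$$
The constant $C_\vep'$ does not depend on $J$, so we may fix $J$ with $J^\vep\ge C_\vep'$. Take $u=P_{R^2}f$ with $\norm{f}{q}=1$. By analyticity $\norm{u-P_{J^2r^2}u}{q}\lesssim(r/R)^2$, and so
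$$
\omega_q(u,r)\le J^{-1+3\vep}\,\omega_q(u,Jr)+C\,(r/R)^2\qquad\forall r\ge r_0.
$$
We iterate until the scale exceeds $R$, where we use $\omega_q\le2$. The result is $\omega_q(u,r)\lesssim(r/R)^{1-3\vep}$ for $r\ge r_0$, and then for $r\ge1$ by monotonicity.
\end{proof}

In $L^2$ we can go beyond the exponent one, after subtracting the harmonic functions $c+\xi\cdot h$. For $u$ in the domain of $\cL$ in $L^2$, define the \emph{excess}
$$
\cE(u,r)=\frac1r\,\inf_{\xi\in L^2(G;\BR^d)}\ \sup_{g\in B_r}\norm{\partial_gu-\xi\cdot\partial_gh}{2}.
$$

\begin{proposition} \label{p: excess}
There is $\kappa_0$ in $(0,1)$ such that
$$
\cE(P_{R^2}f,r)\lesssim R^{-1}(r/R)^{\kappa_0}\,\norm{f}{2}\qquad\forall r,R\ge1.
$$
\end{proposition}

\begin{proof}
Put $e(r)=\cE(u,r)+r\norm{\cL u}{2}$. We claim that there is $\Theta'$, independent of $u$, such that for each $s\ge\Theta'$ some $r$ in $[s/\Theta',s/4]$ satisfies $e(r)\le e(s)/2$. Since $r\,e(r)$ is nondecreasing, iteration of the claim gives $e(r)\lesssim(r/R)^{\kappa_0}e(R)$ for $1\le r\le R$. If $u=P_{R^2}f$, then $\cE(u,r)\lesssim\norm{f}{2}/R$ for all $r$ by (\ref{f: omega}), and $e(R)\lesssim\norm{f}{2}/R$. So it remains to prove the claim.

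Let $s'\ge1$, $F=F_{As'}$ and $F'=F'_{As'}$. We choose the constant $A$ so large that $\varphi_z=(1-d(\cdot,zFB_{s'})/s')_+$ vanishes off $zF'$, for every $z$. Then $F'\subset B_s$, where $s=CAs'$. Take $\xi$ nearly optimal in the definition of $\cE(u,s)$, and put
$$
v_z=u-u(z)-\xi(z)\cdot(h-h(z)),\qquad
\mathbf u(y)=\bigl(|F|^{-1/2}\varphi_z(y)\,v_z(y)\bigr)_{z\in G}.
$$
We regard $\mathbf u$ as a function with values in $\cH=L^2(G)$. Since $\cL v_z=\cL u$,
$$
\int|\nabla(\varphi_zv_z)|^2=\int|\nabla\varphi_z|^2v_z^2+\int\varphi_z^2\,v_z\,\cL u
\lesssim\int_{zF'}\bigl(s^{-2}v_z^2+s^2|\cL u|^2\bigr).
$$
Now $v_z(zg)=(\partial_gu-\xi\cdot\partial_gh)(z)$. Integration in $z$ gives $[\mathbf u]\lesssim\norm{\nabla\mathbf u}{2}\lesssim e(s)$.

Apply Proposition~\ref{p: affine} to $\mathbf u$, with $s'$ in place of $R$. We obtain a scale $r$ and a slope $\Xi(y,z)$ in $L^2(G\times G;\BR^d)$. Since $\partial_gh-\beta(g)$ is uniformly bounded and $\delta r\ge1$,
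$$
\norm{\partial_g\mathbf u-\Xi\cdot\partial_gh}{2}\lesssim\delta\,r\,e(s)\qquad\forall g\in B_r.
$$
If $y\in zF$, then the $z$ component of $\partial_g\mathbf u(y)$ is $|F|^{-1/2}(\partial_gu(y)-\xi(z)\cdot\partial_gh(y))$. For each $y$ we take the inner product with the unit vector $|F|^{-1/2}\mathbf 1_{yF^{-1}}$ of $\cH$. This yields $\norm{\partial_gu-\xi'\cdot\partial_gh}{2}\lesssim\delta\,r\,e(s)$, where
$$
\xi'(y)=\frac1{|F|}\int_{yF^{-1}}\bigl(\xi(z)+|F|^{1/2}\,\Xi(y,z)\bigr)\wrt z
$$
belongs to $L^2$. Hence $e(r)\le C\delta\,e(s)$, with $C$ independent of $\delta$. The claim follows on choosing $\delta$ small.
\end{proof}

We now combine the last two propositions. The operator $X$ below extracts the slope of a function with respect to $h$.

\begin{theorem} \label{t: gradient}
There is a linear operator $X$, from scalar functions to $\BR^d$-valued functions, with the following properties. For each $p$ in $[2,\infty)$ there is $\kappa>0$ such that, for all $t\ge1$ and $s>0$:
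\begin{enumerate}
\item[(i)] $|Xu|^2\lesssim P_1(|\nabla u|^2)$ pointwise;
\item[(ii)] $\opnorm{XP_t}{p}\lesssim t^{-1/2}$;
\item[(iii)] $\opnorm{(\nabla-\nabla h\cdot P_1X)P_t}{p}\lesssim t^{-1/2-\kappa}$;
\item[(iv)] $\opnorm{Q_sP_1XP_t}{2}\lesssim t^{-1/2}\min(s/t,t/s)^\kappa$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $Y$ be the average of $\rho(g)$ over $B_1$. Then $Yh-\beta$ is bounded. So, for a large fixed $n$, the vectors $\partial_{a_i^n}Yh(x)=n\beta(a_i)+O(1)$ form a basis of $\BR^d$, uniformly in $x$. Write $\beta-Yh=\sum_ic_i\,\partial_{a_i^n}Yh$ with bounded functions $c_i$, and put
$$
E=Y+\sum_ic_i\,\partial_{a_i^n}Y,\qquad
X_ru=r^{-1}\bigl(\partial_{a_i^r}Eu\bigr)_{i=1}^d,\qquad X=X_1,
$$
where $r$ is a power of two. Then $E1=1$ and $Eh=\beta$, so that
\begin{equation} \label{f: reproduce}
X_r(c+\xi\cdot h)=\xi\qquad\forall c\in\BR\quad\forall\xi\in\BR^d.
\end{equation}
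The operator $X$ annihilates the constants, and has a bounded kernel supported within a bounded distance of the diagonal. So (i) follows from the local Poincar\'e inequality and the local lower bound for $p_1$.

We have $|X_ru(x)|\le\int|u(xg)|\wrt\mu_r(g)$, for a measure $\mu_r$ of mass $O(1/r)$ supported in $B_{Cr}$. By (\ref{f: reproduce}), in evaluating $(X_r-X_{2r})u$ or $\partial_gX_ru$ at $x$ we may first subtract $u(x)+\xi(x)\cdot(h-h(x))$ from $u$. Minkowski's inequality then gives
\begin{equation} \label{f: Xr}
\norm{(X_r-X_{2r})u}{2}+\omega_2(X_ru,r)\lesssim\cE(u,Cr),
\qquad
\norm{X_ru}{q}\lesssim\omega_q(u,r)/r.
\end{equation}
We make the same subtraction in the interior gradient estimate on the unit ball of $M$ centred at $x$, and integrate in $x$. This gives
\begin{equation} \label{f: interior}
\begin{aligned}
\norm{\nabla u-\nabla h\cdot Xu}{2}&\lesssim\cE(u,C)+\norm{\cL u}{2},\\
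\norm{\nabla u}{q}&\lesssim\omega_q(u,1)+\norm{\cL u}{q}.
\end{aligned}
\end{equation}

Put $R=\sqrt t$ and fix $q>p$. By (\ref{f: Xr}) and Propositions~\ref{p: excess} and~\ref{p: Holder}, for $r\le R$ the operator $(X_r-X_{2r})P_t$ has norm $O(R^{-1}(r/R)^{\kappa_0})$ on $L^2$, and norm $O(R^{-1}(r/R)^{-\vep})$ on $L^q$ for every $\vep>0$. By interpolation its norm on $L^p$ is $O(R^{-1}(r/R)^\kappa)$ for some $\kappa>0$. We sum over $r$, use $\opnorm{X_r}{p}\lesssim1/r$ for the first $r$ exceeding $R$, and obtain (ii).

The same telescoping sum in $L^2$, stopped at the scale $r$, gives
$$
\omega_2(XP_tf,r)\lesssim R^{-1}(r/R)^{\kappa_0}\norm{f}{2}.
$$
By Lemma~\ref{l: local},
\begin{equation} \label{f: smooth slope}
\opnorm{(I-P_s)XP_t}{2}\lesssim t^{-1/2}(s/t)^{\kappa_0/2}\qquad\forall s\ge1.
\end{equation}
By (\ref{f: interior}) and (\ref{f: smooth slope}), the operator in (iii) has norm $O(R^{-1-\kappa_0})$ on $L^2$. By (\ref{f: Xr}), (\ref{f: interior}) and Proposition~\ref{p: Holder}, it has norm $O(R^{-1+\vep})$ on $L^q$. Interpolation gives (iii).

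Finally, $\norm{Q_sP_1v}{2}\le\norm{(I-P_s)v}{2}$ and $\norm{Q_sP_1v}{2}\le s\norm{(I-P_1)v}{2}$ by the spectral theorem. So (iv) follows from (\ref{f: smooth slope}) when $s\le t$. When $s\ge t$, we use the boundedness of $E$ on $L^2$ and the estimate $\opnorm{Q_s\partial_{a_i}}{2}=\opnorm{\partial_{a_i^{-1}}Q_s}{2}\lesssim s^{-1/2}$.
\end{proof}

\section{Boundedness of the Riesz transform} \label{s: Riesz}

It remains to sum over all scales, without the help of a Calder\'on--Zygmund decomposition. We split a square function into a weighted $L^2$ part and a part controlled by $p$th powers, on the model of the Burkholder--Rosenthal inequality for martingales. Integration by parts against a smoothed weight is also used in \cite{CDLY}.

\begin{lemma} \label{l: weight}
Suppose that $m\in(1,2]$ and that $w$ is a nonnegative function in $L^m$. Put $w_t=P_tw$ and $\Phi(t)=\norm{w_t}{m}^m$. Then $\norm{w_s^{m/2}-w_t^{m/2}}{2}^2\lesssim|\Phi(s)-\Phi(t)|$.
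\end{lemma}

\begin{proof}
For $a,b\ge0$ we have $(a^{m/2}-b^{m/2})^2\lesssim a^m-b^m-mb^{m-1}(a-b)$. Take $a=w_s(y)$ and $b=w_{s+\tau}(x)$, and integrate against $p_\tau(x,y)$. The linear term vanishes, so that
$$
\iint p_\tau(x,y)\,\bigl(w_s(y)^{m/2}-w_{s+\tau}(x)^{m/2}\bigr)^2\wrt x\wrt y\lesssim\Phi(s)-\Phi(s+\tau).
$$
Let $t=s+2\tau$. Write the same inequality with $s+\tau$ in place of $s$ and with $x$ and $y$ interchanged. The triangle inequality in $L^2(p_\tau(x,y)\wrt x\wrt y)$ gives the result.
\end{proof}

\begin{theorem} \label{t: positive}
Suppose that $\Gamma$ is admissible and that $M$ is a $\Gamma$-cover. Then $\cR$ is bounded on $L^p$ for all $p$ in $[2,\infty)$.
\end{theorem}

\begin{proof}
Let $f\in C_c^\infty(M)$ and $u_t=t^{1/2}P_tQ_tf$. Then $\cR f=c\int_0^\infty\nabla u_t\wrt t/t$ in $L^2$. We may truncate the integral at a large time, provided that our bounds are uniform.

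The integral over $(0,1)$ is $\nabla(I+\cL)^{-1/2}\varphi(\cL)f$, where
$$
\varphi(z)=(1+z)^{1/2}\int_0^1t^{1/2}z\,\e^{-2tz}\wrt t.
$$
It is bounded on $L^p$ by (S2) and (S3). In the integral over $(1,\infty)$ we may replace $\nabla u_t$ by $\nabla h\cdot P_1Xu_t$, by Theorem~\ref{t: gradient}~(iii). Now $\nabla h$ is bounded and $I=c\int_0^\infty Q_{\sigma t}^2\wrt\sigma/\sigma$. So it suffices to show that $\int_0^\infty\opnorm{\cS_\sigma}{p}\wrt\sigma/\sigma$ is finite, where
$$
\cS_\sigma f=\int_1^\infty Q_{\sigma t}^2\,P_1Xu_t\,\frac{\mathrm dt}{t}.
$$
By the dual form of (S1) and Theorem~\ref{t: gradient}~(iv),
$$
\norm{\cS_\sigma f}{2}^2\lesssim\int_1^\infty\norm{Q_{\sigma t}P_1Xu_t}{2}^2\,\frac{\mathrm dt}{t}
\lesssim\min(\sigma,1/\sigma)^{2\kappa}\,\norm{f}{2}^2.
$$
By interpolation, the theorem will follow from the estimate
\begin{equation} \label{f: log}
\opnorm{\cS_\sigma}{q}\lesssim1+|\log\sigma|\qquad\forall q\in[4,\infty).
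\end{equation}

Put $m=q/(q-2)$. Since $Q_s^2=(s\cL)^2P_s\,P_s$, the dual form of (S1) and Jensen's inequality give
$$
\norm{\cS_\sigma f}{q}^2
\lesssim\Bigl\Vert\int_1^\infty|P_{\sigma t+1}Xu_t|^2\,\frac{\mathrm dt}{t}\Bigr\Vert_{q/2}
\le\sup_w\int_1^\infty\!\!\int_M|Xu_t|^2\,w_{\sigma t+1}\,\frac{\mathrm dt}{t},
$$
where $w$ runs over the nonnegative functions in $C_c^\infty(M)$ with $\norm{w}{m}=1$. We split the weight by the inequality
$$
w_{\sigma t+1}\lesssim w_t+z_t,\qquad z_t=\bigl|w_{\sigma t+1}^{m/2}-w_t^{m/2}\bigr|^{2/m}.
$$

For the first term, Theorem~\ref{t: gradient}~(i) and integration by parts give
$$
\begin{aligned}
\int|Xu_t|^2w_t\lesssim\int|\nabla u_t|^2w_{t+1}
&=\int u_t\,(\cL u_t)\,w_{t+1}-\frac12\int u_t^2\,\cL w_{t+1}\\
&\lesssim\int\bigl(t^{-1}u_t^2+t\,|\cL u_t|^2\bigr)\,w^*,
\end{aligned}
$$
where $w^*=\sup_s(P_sw+|Q_sw|)$. Here $t^{-1/2}u_t=t\cL P_{2t}f$ and $t^{1/2}\cL u_t=(t\cL)^2P_{2t}f$. By H\"older's inequality and (S1), the integral with respect to $\mathrm dt/t$ is $O(\norm{f}{q}^2)$.

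For the second term, H\"older's inequality gives the bound
$$
\Bigl(\int_1^\infty\norm{Xu_t}{q}^q\,\frac{\mathrm dt}{t}\Bigr)^{2/q}
\Bigl(\int_1^\infty\norm{z_t}{m}^m\,\frac{\mathrm dt}{t}\Bigr)^{1/m}.
$$
By Theorem~\ref{t: gradient}~(ii), $\norm{Xu_t}{q}\lesssim\norm{Q_tf}{q}$. Since $|Q_tf|^q\le|Q_tf|^2\sup_s|Q_sf|^{q-2}$, the first factor is $O(\norm{f}{q}^2)$ by (S1). By Lemma~\ref{l: weight}, $\norm{z_t}{m}^m\lesssim|\Phi(\sigma t+1)-\Phi(t)|$. The function $\Phi$ decreases and takes values in $[0,1]$, and $\sigma t\le\sigma t+1\le(\sigma+1)t$. Hence the last integral is $O(|\log\sigma|+\log(\sigma+1))$. This proves (\ref{f: log}).
\end{proof}

\section{An obstruction from random walks} \label{s: obstruction}

From now on $\Gamma$ is no longer assumed admissible. Since $\cL^{1/2}=\cR^*\nabla$, boundedness of $\cR$ on $L^p$ implies the reverse inequality
\begin{equation} \label{f: reverse}
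\norm{\cL^{1/2}f}{q}\lesssim\norm{\nabla f}{q}\qquad\forall f\in C_c^\infty(M)
\end{equation}
for the conjugate exponent $q$. We show that already this weaker inequality restricts the speed of random walks on $\Gamma$.

\begin{theorem} \label{t: speed}
Suppose that $\Gamma$ is amenable, that $1<q<s\le2$, and that (\ref{f: reverse}) holds on some $\Gamma$-cover $M$. Let $b$ be a map from $\Gamma$ to a real $L^s$ space such that $\norm{b(\gamma)-b(\gamma')}{s}=\psi(\gamma^{-1}\gamma')$ for some function $\psi$. Let $W_n$ be a random walk on $\Gamma$ with symmetric finitely supported steps. Then there is $C$ such that
$$
\BP\bigl(\psi(W_n)>\lambda\sqrt n\bigr)\le C/\lambda\qquad\forall n\ge1\quad\forall\lambda>0.
$$
\end{theorem}

\begin{proof}
Let $Z$ be the symmetric $s$-stable process indexed by $L^s$. Thus $Z$ is linear, $\BE\,\e^{iZ(y)}=\exp(-\norm{y}{s}^s)$ and, since $q<s$, $\BE|Z(y)|^q=c\norm{y}{s}^q$. Choose a nonnegative $\chi$ in $C_c^\infty(M)$ which equals $1$ on a small ball $B$ and satisfies $\sum_\gamma\chi(\gamma^{-1}x)=1$. Fix $n$ and $\vep>0$, let $\Omega$ run through a right F{\o}lner sequence in $\Gamma$, and put
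$$
F(\gamma)=\mathbf 1_\Omega(\gamma)\,\e^{i\vep Z(b(\gamma))},
\qquad
f(x)=\sum_\gamma F(\gamma)\,\chi(\gamma^{-1}x).
$$
Locally, $\nabla f$ is controlled by the differences $F(\gamma)-F(\gamma')$ with $\gamma^{-1}\gamma'$ in a fixed finite set. Hence
$$
\BE\norm{\nabla f}{q}^q\lesssim\vep^q|\Omega|+o(|\Omega|),
\qquad
\norm{f}{q'}^{q'}\lesssim|\Omega|.
$$
Put $v=(I+n\cL)^{-1}f$. By (S2) and (\ref{f: reverse}), $\norm{f-v}{q}\lesssim\sqrt n\,\norm{\nabla f}{q}$. Therefore
\begin{equation} \label{f: K}
\BE\bigl(\norm{f-v}{2}^2+n\norm{\nabla v}{2}^2\bigr)=\BE\langle f-v,f\rangle
\lesssim\vep\sqrt n\,|\Omega|+o(|\Omega|).
\end{equation}

For $\varphi$ in $\ell^2(\Gamma)$ put $D_n(\varphi)=\sum_{\gamma,g}\BP(W_n=g)\,|\varphi(\gamma g)-\varphi(\gamma)|^2$. Then $D_n(\varphi)\le4\norm{\varphi}{2}^2$, and $D_n(\varphi)\le nD_1(\varphi)$ because $1-x^n\le n(1-x)$ on $[-1,1]$. Let $\bar v(\gamma)$ be the average of $v$ over $\gamma B$. Since $f=F(\gamma)$ on $\gamma B$, we have $\norm{F-\bar v}{2}\lesssim\norm{f-v}{2}$. The local Poincar\'e inequality gives $D_1(\bar v)\lesssim\norm{\nabla v}{2}^2$. Thus
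$$
D_n(F)\le2D_n(F-\bar v)+2D_n(\bar v)\lesssim\norm{f-v}{2}^2+n\norm{\nabla v}{2}^2.
$$
We take the expectation over $Z$, divide by $|\Omega|$ and pass to the limit along the F{\o}lner sequence. By (\ref{f: K}),
$$
1-\BE\exp\bigl(-\vep^s\psi(W_n)^s\bigr)\lesssim\vep\sqrt n.
$$
The choice $\vep=1/(\lambda\sqrt n)$ gives the theorem.
\end{proof}

If a group $H$ acts on a set $Y$, we write $L\wr_YH=(\bigoplus_YL)\rtimes H$. The ordinary wreath product $L\wr H$ is the case $Y=H$.

\begin{theorem} \label{t: negative}
Suppose that $L$ and $H$ are finitely generated, and that $\Gamma$ is an amenable group which maps onto one of the following:
\begin{enumerate}
\item[(i)] $L\wr_YH$, where $L$ is infinite and $H$ acts transitively on the infinite set $Y$;
\item[(ii)] $L\wr H$, where $L$ is finite and nontrivial and $H$ is not virtually cyclic.
\end{enumerate}
Then, on every $\Gamma$-cover, (\ref{f: reverse}) fails for all $q$ in $(1,2)$, and $\cR$ is unbounded on $L^p$ for all $p>2$.
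\end{theorem}

\begin{proof}
Fix $s$ in $(q,2)$. We construct a map $b$ and a walk $W_n$ on the wreath product which violate the conclusion of Theorem~\ref{t: speed}. Both lift to $\Gamma$.

Let $l_k$ be a lazy simple random walk on $L$. Put $\theta=s/2$ in case (i) and $\theta=0$ in case (ii). There is a map $b_0$ from $L$ to a real Hilbert space $\cH$, with $b_0(1)=0$ and left invariant distances, such that
\begin{equation} \label{f: lamp}
\BP\bigl(\norm{b_0(l_k)}{}^s\ge c\,k^\theta\bigr)\ge c\qquad\forall k\ge1.
\end{equation}
In case (ii) take $b_0(l)=\mathbf 1_{\{l\}}-\mathbf 1_{\{1\}}$ in $\ell^2(L)$. In case (i) the group $L$ is infinite and amenable, so it has a nonconstant equivariant harmonic map $b_0$ into a Hilbert space \cite{LP}. Then $b_0(l_k)$ is a martingale with bounded increments, whose second moment is proportional to $k$ and whose fourth moment is $O(k^2)$. The Paley--Zygmund inequality gives (\ref{f: lamp}).

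For an element $\gamma$ with lamp configuration $\phi:Y\to L$, put $b(\gamma)=(b_0(\phi(y)))_{y\in Y}$. This lies in $\ell^s(Y;\cH)$, which embeds isometrically in an $L^s$ space, and $b$ has left invariant distances. Fix $o$ in $Y$. One step of $W_n$ consists of a lazy step of the lamp at $o$, a step of a simple random walk $S_n$ on $H$, and another lazy step of the lamp at $o$. Given the path of $S$, the lamp at $y$ has made at least $N_y$ steps by time $n$, where $N_y$ is the number of $k<n$ with $S_ko=y$. We have
$$
\sum_yN_y=n,\qquad\BE\sum_yN_y^2\le2n\,g(n),\qquad\hbox{where}\quad g(n)=\sum_{k<n}\BP(S_ko=o).
$$
By the inequalities of H\"older and Markov, with probability at least $1/2$,
$$
\sum_{y:\,N_y>0}N_y^\theta\ge n^{2-\theta}\Bigl(\sum_yN_y^2\Bigr)^{\theta-1}\ge c\,n\,g(n)^{\theta-1}.
$$
If each term of a finite sum of nonnegative random variables is at least $t_y$ with probability at least $c$, then the sum is at least $(c/2)\sum t_y$ with probability at least $c/2$. So (\ref{f: lamp}) gives
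$$
\BP\bigl(\psi(W_n)^s\ge c\,n\,g(n)^{\theta-1}\bigr)\ge c.
$$
In case (i), $g(n)=o(n)$ by the mean ergodic theorem in $\ell^2(Y)$. In case (ii), $H$ has at least quadratic growth, so $\BP(S_k=1)\lesssim1/k$ by a theorem of Varopoulos \cite{VSC}, and $g(n)\lesssim\log(n+1)$. In both cases $n\,g(n)^{\theta-1}/n^{s/2}\to\infty$, as required.
\end{proof}

\begin{remark}
The proofs in this section apply, with $f=F$, to the discrete Laplacian of any Cayley graph of $\Gamma$. So the discrete Riesz transforms of these groups are unbounded on $\ell^p$ for all $p>2$, for every finite generating set.
\end{remark}

\section{Applications} \label{s: Applications}

Recall that $\cR$ is always bounded for $p$ in $(1,2]$ \cite{CJLL}. If $\Gamma$ is nonamenable, then every $\Gamma$-cover has a spectral gap \cite{Br}, and $\cR$ is bounded for all $p$ in $(1,\infty)$ (see \cite{Ba} and \cite[Theorem~1.9]{ACDH}).

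\begin{theorem} \label{t: linear}
Suppose that $k$ is a field of characteristic zero.
\begin{enumerate}
\item[(i)] If $k$ is algebraic over $\BQ$ and $\Gamma\subset\GL_n(k)$, then the Riesz transform of every $\Gamma$-cover is bounded on $L^p$ for all $p$ in $(1,\infty)$. In particular, this holds if $\Gamma$ is virtually polycyclic.
\item[(ii)] Otherwise there is a finitely generated $\Gamma\subset\GL_2(k)$ such that the Riesz transform of every $\Gamma$-cover is unbounded on $L^p$ for all $p>2$.
\end{enumerate}
\end{theorem}

\begin{proof}
In (i) the group $\Gamma$ is finitely generated, so it is linear over a number field, and hence over $\BQ$. By the Tits alternative \cite{Ti} it is either nonamenable or virtually solvable. In the second case Proposition~\ref{p: admissible}~(ii) and Theorem~\ref{t: positive} apply. Virtually polycyclic groups are linear over $\BZ$ by the Auslander--Swan theorem.

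For (ii), let $t$ in $k$ be transcendental. The affine maps $x\mapsto tx$ and $x\mapsto x+1$ generate a copy of $\BZ\wr\BZ$, to which Theorem~\ref{t: negative} applies.
\end{proof}

\begin{theorem} \label{t: wreath}
Suppose that $M$ is an $(L\wr H)$-cover, with $L$ nontrivial and $H$ infinite. If $L\wr H$ is nonamenable, or if $L$ is finite and $H$ is virtually cyclic, then $\cR$ is bounded on $L^p$ for all $p$ in $(1,\infty)$. In every other case it is bounded for $p$ in $(1,2]$ and unbounded for all $p>2$.
\end{theorem}

\begin{proof}
If $L$ is finite and $H$ contains $\BZ$ with index $j$, then $L^j\wr\BZ$ has finite index in $L\wr H$. So Proposition~\ref{p: admissible}~(i) and Theorem~\ref{t: positive} apply. The remaining amenable cases are covered by Theorem~\ref{t: negative}.
\end{proof}

\begin{corollary} \label{c: universal}
\begin{enumerate}
\item[(i)] Suppose that $M_0$ is a closed Riemannian manifold of dimension at most three with infinite fundamental group. Then the Riesz transform of its universal cover is bounded on $L^p$ for all $p$ in $(1,\infty)$.
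\item[(ii)] In each dimension $n\ge4$ there is a closed manifold $M_0$ such that, for every metric on $M_0$, the Riesz transform of the universal cover is unbounded on $L^p$ for all $p>2$.
\item[(iii)] Every closed orientable hyperbolic surface has a Galois cover whose Riesz transform is unbounded on $L^p$ for all $p>2$.
\end{enumerate}
\end{corollary}

\begin{proof}
In dimension at most three, $\pi_1(M_0)$ either contains a nonabelian free group or is virtually polycyclic; in dimension three this is a consequence of geometrisation \cite{AFW}. So (i) follows from Theorem~\ref{t: linear}.

For (ii), let $H$ be Houghton's group of those permutations of $Y=\{1,2,3\}\times\mathbb N$ which are eventually translations on each of the three rays. It is an extension of a locally finite group by $\BZ^2$, hence amenable, and it is finitely presented \cite{Bn}. Its action is $2$-transitive, and the point stabilisers are isomorphic to $H$. By a theorem of Cornulier \cite{C}, $L\wr_YH$ is finitely presented whenever $L$ and $H$ are finitely presented, the stabilisers are finitely generated, and there are finitely many orbits on $Y\times Y$. Thus the amenable group $\BZ\wr_YH$ is finitely presented, and it is the fundamental group of a closed manifold of any dimension $n\ge4$. Now apply Theorem~\ref{t: negative}~(i).

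For (iii), the fundamental group of the surface maps onto a free group of rank two, and hence onto $\BZ\wr\BZ$.
\end{proof}

\end{document}
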